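\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathcal S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Propagation of chaos up to the collisional time scale\\ for mean-field fermions near stable equilibria}
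\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stable equilibria of mean-field equations are expected to survive in the underlying Hamiltonian system of $N$ particles until the collisional time $t\sim N$, whereas the standard estimates stop at $t\sim\log N$. This paper establishes the expected lifetime as a lower bound, up to a factor $N^\eta$ with $\eta>0$ arbitrary, for the many-body Schr\"odinger equation with relativistic kinetic energy and smooth interaction. For a class of non-thermal equilibria that decrease with the energy, we bound the relative entropy linearly in time. The proof combines the uniform-in-time stability of the $N$-body flow with a one-step consistency estimate, which replaces the interacting evolution by a short linear combination of non-interacting ones. We also reach the times $N^{2/3-\eta}$ for non-relativistic fermions and $N^{2/7-\eta}$ for classical particles whose interaction is a trigonometric polynomial.
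\end{abstract}

\section{Introduction}

\subsection{The many-body system and its mean-field limit}

Let $\T^d=(\R/2\pi\Z)^d$, $\mathfrak h=L^2(\T^d)$ and $p=-i\hbar\nabla$. We consider $N\geq2$ fermions, with Hamiltonian $H=K+W$ on $\bigwedge^N\mathfrak h$ given by
\begin{equation}\label{eq:H}
K=\sum_{j=1}^N\eps(p_j),\qquad W=\sum_{j=1}^NU(x_j)+\frac1{2N}\sum_{j,k=1}^NV(x_j-x_k).
\end{equation}
The potentials $U$ and $V=\sum_q\widehat V(q)\e^{iq\cdot x}$ are real and smooth, and $V$ is even. The kinetic energy depends on a speed of light $c\in[1,\infty]$:
\[
\eps(p)=c\sqrt{c^2+|p|^2}-c^2\quad\text{if }c<\infty,\qquad\qquad \eps(p)=\tfrac12|p|^2\quad\text{if }c=\infty .
\]
A density matrix $\rho_0$ on $\bigwedge^N\mathfrak h\subset\mathfrak h^{\otimes N}$ evolves into $\rho_t=\mathcal U_t\rho_0\mathcal U_t^*$, where $\mathcal U_t=\e^{-itH/\hbar}$. We write $\av X_t=\tr(\rho_tX)$, and $\dG(a)=\sum_ja_j$ for an operator $a$ on $\mathfrak h$. The one-particle density matrix $\gamma_t$ is defined by $\tr(a\gamma_t)=\av{\dG(a)}_t$, so it has trace $N$. We always assume that, for some fixed numbers $A$ and $m_n$,
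\begin{equation}\label{eq:standing}
N^{-A}\leq\hbar\leq1,\qquad \av{|p_1|^n}_0\leq m_n\quad\text{for all }n\geq1 .
\end{equation}
This includes the usual scaling $\hbar=N^{-1/d}$ and the nearly classical regime $\hbar\ll N^{-1/d}$.

The mean-field approximation of~\eqref{eq:H} is the Hartree equation
\begin{equation}\label{eq:hartree}
i\hbar\,\partial_t\gamma=[h_\gamma,\gamma],\qquad h_\gamma=\eps(p)+U+V\star\varrho_\gamma,\qquad\varrho_\gamma(x)=N^{-1}\gamma(x,x),
\end{equation}
whose limit as $\hbar\to0$ is the Vlasov equation. We study the following stationary solutions.

\begin{assumption}\label{ass:stable}
The operator $\gamma$ has trace $N$ and satisfies $\gamma=(1+\e^{\varphi(h_\gamma)})^{-1}$, where $\varphi\in C^1(\R)$ may depend on~$N$. For some fixed $\alpha$ and $\beta$,
\begin{equation}\label{eq:stable}
0<\alpha\leq\varphi'\leq\beta,\qquad 8\beta\sum_{q\in\Z^d}\max\{-\widehat V(q),0\}<1 .
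\end{equation}
\end{assumption}

The second condition holds for every repulsive interaction, $\widehat V\geq0$, whatever its strength. An affine $\varphi$ gives the thermal Fermi--Dirac state. For any other $\varphi$, the state is stationary only in the mean-field approximation, and collisions should eventually destroy it. According to the Lenard--Balescu theory, this takes a time of order $N$ when $d\geq2$, and longer for homogeneous states when $d=1$; see~\cite{CDR}. The problem considered here is to prove, from the Hamiltonian dynamics, that it does not happen earlier.

\subsection{Literature review}

\paragraph{Local-in-time mean-field limits.}
For classical particles, the limit goes back to~\cite{BH,Dob}, and relative entropy estimates are given in~\cite{JW}. For fermions it was obtained in~\cite{NS,Spohn}. Quantitative results cover pure states~\cite{BPS}, the relativistic dispersion~\cite{BPSrel}, mixed states~\cite{BJPSS} and singular potentials~\cite{CLS}. These error bounds grow at least exponentially in time, so they give no information beyond $t\sim\log N$. Without a stability assumption, this limitation is real in the classical setting~\cite{HKN}.

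\paragraph{Longer times near stable equilibria.}
For the mean-field equations, equilibria that decrease with the energy are stable for all times by the rearrangement argument of Gardner~\cite{Gardner}; see~\cite{MRW} for a quantum version. That argument uses the conservation of the Casimir functionals $\tr\Phi(\gamma)$. The $N$-body dynamics does not conserve them. It does conserve the total entropy and the energy, but these control only thermal states and ground states.

The closest earlier work is that of Caglioti and Rousset~\cite{CR1,CR2}. They proved that classical particle approximations of certain stable equilibria remain valid for a time polynomial in $N$. For homogeneous states of the Hamiltonian mean-field model, $V=-\cos x$, the lifetime usually quoted from their work is $N^{1/8}$. Lenard--Balescu corrections have been justified on times much shorter than $N$~\cite{Due,DSR}, and the time $t\sim N$ has been reached for a simplified hierarchy~\cite{DLB}. For the many-body Schr\"odinger equation, we know of no result beyond logarithmic times for the non-thermal states of Assumption~\ref{ass:stable}.

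\paragraph{Uniform-in-time propagation of chaos for dissipative models.}
Gerber and Vaes~\cite{GV} treated the Cucker--Smale model by writing the total error as a telescoping sum of short-time consistency errors. Each of these is transported by the interacting flow, which is stable uniformly in time, and flocking makes their sum finite. Uniform-in-time results for other dissipative systems include~\cite{HHK,KRT,FLW}.

\subsection{Contribution and organization of the paper}

We carry the telescoping argument of~\cite{GV} over to a setting without dissipation. Section~\ref{sec:main} contains the results, the principal one being Theorem~\ref{thm:main}. Three auxiliary lemmas are stated in Section~\ref{sec:aux}. The results are derived from them in Sections~\ref{sec:casimir}--\ref{sec:classical}, and the lemmas are proved in Section~\ref{sec:auxproofs}.

\section{Main results}\label{sec:main}

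\paragraph{Preliminaries.}
Let $\gamma$ be an operator on $\mathfrak h$ with $0<\gamma<1$ and $\tr\gamma=N$. For fermions, the role of a product measure is played by the quasi-free state $\omega=\bigoplus_{n\geq0}\omega^n$, where
\[
\omega^n=\det(1-\gamma)\,\Bigl(\frac{\gamma}{1-\gamma}\Bigr)^{\otimes n}\quad\text{on }\textstyle\bigwedge^n\mathfrak h .
\]
We measure chaos by the relative entropy, which we do not divide by $N$:
\[
\Ent(\rho)=S(\rho\,|\,\omega^N)\geq0,\qquad S(\rho\,|\,\sigma)=\tr\rho(\log\rho-\log\sigma).
\]
Thus $\rho$ is chaotic when $\Ent(\rho)=o(N)$. For $\eta>0$, let
\[
\mathcal M_\eta(t)=\begin{cases}N^\eta\,c\,(1+t)&\text{if }c<\infty,\\ N^\eta(1+t)^{3/2}&\text{if }c=\infty.\end{cases}
\]
Constants $C$ may depend on $d,U,V,A,(m_n),\alpha,\beta$ and $\eta$, but not on $N,\hbar,c,t$ or $\rho_0$. The operator, trace and Hilbert--Schmidt norms are denoted by $\norm\cdot$, $\norm\cdot_1$ and $\norm\cdot_2$. Eigenvalues $\lambda_1,\lambda_2,\dots$ are listed in non-increasing order.

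The Hartree flow preserves eigenvalues. Our first result says that the many-body flow respects a one-sided form of this constraint for a long time. It requires neither stationarity nor stability.

\begin{proposition}[Persistence of the Casimir constraints]\label{prop:casimir}
Let $0<\gamma<1$ have trace $N$, and let $\eta>0$. For all $t\geq0$ and $r\geq1$,
\[
\frac1N\sum_{i=1}^r\lambda_i(\gamma_t)\leq\frac1N\sum_{i=1}^r\lambda_i(\gamma)+C\Bigl(\frac{\Ent(\rho_0)+\mathcal M_\eta(t)}N\Bigr)^{1/2}.
\]
\end{proposition}

Near a stable equilibrium we can control the whole $N$-body state.

\begin{theorem}[Propagation of chaos up to the collisional time scale]\label{thm:main}
Let Assumption~\ref{ass:stable} hold, and let $\eta>0$. Then
\begin{equation}\label{eq:main}
\forall t\geq0,\qquad\Ent(\rho_t)\leq C\bigl(\Ent(\rho_0)+\mathcal M_\eta(t)\bigr),\qquad\frac{\norm{\gamma_t-\gamma}_1}N\leq C\Bigl(\frac{\Ent(\rho_0)+\mathcal M_\eta(t)}N\Bigr)^{1/2}.
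\end{equation}
In particular, suppose that $\Ent(\rho_0)=o(N)$. Then $\Ent(\rho_t)+\norm{\gamma_t-\gamma}_1=o(N)$ uniformly for $t\leq N^{1-\eta}$ if $c$ is finite and fixed, or more generally if $c=N^{o(1)}$. The same holds uniformly for $t\leq N^{2/3-\eta}$ if $c=\infty$.
\end{theorem}

In the terminology of~\cite{GV}, stability is free here, because $\mathcal U_t$ is unitary. However, nothing decays, so the consistency errors can be summed only if each is smaller than a high power of $1/N$. A single mean-field evolution is far from being that accurate. We therefore compare one step of the dynamics with a linear combination of non-interacting evolutions. After a time $t$, the coefficients have total mass at most $\e^{C\mathcal M_\eta(t)}$. Each non-interacting evolution obeys Gardner's constraint up to an exponentially small probability, and this pays for the mass of the coefficients.

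Several ingredients are borrowed. The expansion of the interaction is a bounded version of the Hubbard--Stratonovich transformation~\cite{Hub}. Tracking the $\ell^1$ norm of such expansions is standard in the simulation of quantum circuits~\cite{BBC}, and the splitting estimate comes from~\cite{Suzuki,CSTWZ}. Our exponential form of Gardner's inequality is modelled on Jarzynski's identity~\cite{Jar}. The heuristic that a signal of bounded bandwidth needs a time of order $N$ to compress phase space is familiar from stochastic cooling~\cite{vdM}.

Our last result concerns the classical system
\begin{equation}\label{eq:newton}
\dot X_j=P_j,\qquad\dot P_j=-\nabla U(X_j)-\frac1N\sum_{k=1}^N\nabla V(X_j-X_k).
\end{equation}
Let $F_t$ be the law of its solution. We assume that $F_0$ is symmetric and that $\int|p_1|^n\dd F_0\leq m_n$ for all $n$.

\begin{theorem}[Polynomial growth of the entropy for classical particles]\label{thm:classical}
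Let $U$ and $V$ be real analytic. Set $\kappa=0$ if $V$ is a trigonometric polynomial, and $\kappa=d$ otherwise. Let $f=\e^{-\varphi(h)}$ be a probability density on $\T^d\times\R^d$, where $h=\frac12|p|^2+U+V\star\int f\dd p$ and~\eqref{eq:stable} holds. Then, for all $\eta>0$ and $t\geq0$,
\[
S(F_t\,|\,f^{\otimes N})\leq C\Bigl(S(F_0\,|\,f^{\otimes N})+N^\eta(1+t)^{\kappa+7/2}\Bigr).
\]
In particular, if $V$ is a trigonometric polynomial, then chaos propagates up to the time $N^{2/7-\eta}$ in every dimension.
\end{theorem}

\begin{remark}[Scope of the results]
For $d\geq2$ and non-affine $\varphi$, kinetic theory predicts that $\Ent(\rho_t)$ grows at a rate of order one. Theorem~\ref{thm:main} should therefore be optimal for fixed $c<\infty$, up to the factor $N^\eta$. We do not prove a matching lower bound on the entropy. For $c=\infty$ and for classical particles, our exponents fall short of the expected value $1$. In the first case the loss comes from a few possibly very fast particles. In the second there is a further loss from the exponential separation of trajectories. The constant $8$ in~\eqref{eq:stable} is not sharp.
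\end{remark}

\begin{remark}[An admissible initial state]
Let $U=0$ and $\hbar\leq N^{-1/d}$. Take any $\varphi$ satisfying~\eqref{eq:stable}, and shift it by a constant so that the Fourier multiplier $\gamma=(1+\e^{\varphi(h)})^{-1}$, with $h=\eps(p)+\widehat V(0)$, has trace $N$. Then Assumption~\ref{ass:stable} holds. Let $\rho_0=\omega^N/\tr\omega^N$. Under $\omega$, the particle number is a sum of independent Bernoulli variables with mean $N$. Its variance is at most $N$, and $N$ is its most likely value~\cite{Dar}. It follows that $\Ent(\rho_0)=-\log\tr\omega^N\leq C\log N$ and that $\gamma_0\leq2\gamma$. At least $2N$ momenta lie in $[-2,2]^d$, so $\varphi(h)\geq0$ at one of them. Hence $\varphi(h)\geq-C$ everywhere, $\gamma$ is comparable to $\e^{-\varphi(h)}$, and the moment bounds in~\eqref{eq:standing} hold.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

For $M\geq0$, let $\mathcal P(M)$ be the set of operators on $\bigwedge^N\mathfrak h$ that can be written as a countable sum
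\[
\sum_kz_k\,u_k^{\otimes N},\qquad u_k\text{ unitary on }\mathfrak h,\qquad\sum_k|z_k|\leq\e^M .
\]
Clearly $\mathcal P(M)\mathcal P(M')\subset\mathcal P(M+M')$.

The first two lemmas involve a truncated Hamiltonian. Fix $\delta\in(0,1)$ and a final time $t\in[0,N]$. Constants may now also depend on $\delta$. A quantity is called \emph{negligible} if it is at most $C_nN^{-n}$ for every $n$. Set $Q=N^\delta$ and
\[
R=N^2,\quad v_*=c\qquad\text{if }c<\infty,\qquad\qquad R=v_*=N^{3\delta}\sqrt{1+t}\qquad\text{if }c=\infty .
\]
Let $W_Q$ be obtained from $W$ by keeping only the Fourier modes $|q|\leq Q$ of $U$ and $V$. Since the potentials are smooth, $\norm{W-W_Q}$ is negligible. Fix $\zeta\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on the unit ball, and let $\eps_R(p)=\zeta(p/R)\eps(p)$ and $K_R=\sum_j\eps_R(p_j)$. The function $\eps_R$ is bounded, and
\begin{equation}\label{eq:speed}
\norm{\partial^\mu\eps_R}_{L^\infty}\leq C_\mu v_*\qquad\text{for all multi-indices with }|\mu|\geq1 .
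\end{equation}

\begin{lemma}[One-step consistency]\label{lem:consistency}
For every integer $r\geq1$ and every $\tau\in[0,1]$, there is a unitary operator $\Sigma_\tau\in\mathcal P(C_rQ^d\log N)$ such that
\[
\norm{\e^{-i\tau(K_R+W_Q)/\hbar}-\Sigma_\tau}\leq C_r\,\frac{N\tau}\hbar\,(v_*\tau)^r .
\]
\end{lemma}

\begin{lemma}[Absence of fast particles]\label{lem:fast}
Let $\xi_s=\e^{-is(K+W_Q)/\hbar}\rho_0^{1/2}$. Then $\sup_{0\leq s\leq t}\norm{(K-K_R)\xi_s}_2$ is negligible.
\end{lemma}

\begin{lemma}[Concentration in quasi-free states]\label{lem:concentration}
Let $0<\gamma<1$ have trace $N$, and let $a$ be bounded and self-adjoint on~$\mathfrak h$. Then
\begin{equation}\label{eq:laplace}
\tr\bigl(\omega^N\e^{\dG(a)}\bigr)\leq\tr\bigl(\omega\,\e^{\dG(a)}\bigr)\leq\exp\bigl(\tr\gamma(\e^a-1)\bigr).
\end{equation}
If $\norm a\leq1$, then every density matrix $\rho$ on $\bigwedge^N\mathfrak h$ satisfies
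\begin{equation}\label{eq:variance}
\tr\Bigl(\rho\,\bigl(\dG(a)-\tr\gamma a\bigr)^2\Bigr)\leq8N\bigl(\Ent(\rho)+\log3\bigr).
\end{equation}
\end{lemma}

We also use the standard entropy inequality, which follows from the Gibbs variational principle and the Golden--Thompson inequality~\cite{OP}. If $\rho$ is a density matrix, $\sigma$ is positive and trace class, and $X$ is bounded and self-adjoint, then
\begin{equation}\label{eq:entropy}
\tr(\rho X)\leq S(\rho\,|\,\sigma)+\log\tr(\sigma\e^X).
\end{equation}

\section{Proof of Proposition~\ref{prop:casimir}: Persistence of the Casimir constraints}\label{sec:casimir}

We first add up the consistency errors. The resulting approximation is used again in Section~\ref{sec:proofmain}.

\subsection{Long-time approximation by non-interacting evolutions}

\begin{proposition}\label{prop:approx}
Let $\eta>0$ and $t\in[0,N]$. There is a unitary operator $\mathcal T\in\mathcal P(M)$, with $M=C\mathcal M_\eta(t)$, such that for every bounded $X$,
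\begin{equation}\label{eq:approx}
\bigl|\av X_t-\av{\mathcal T^*X\mathcal T}_0\bigr|\leq CN^{-2}\norm X .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\eta<1$, and we take $\delta=\eta/(d+5)$. It suffices to show that $\norm{(\mathcal U_t-\mathcal T)\rho_0^{1/2}}_2\leq CN^{-2}$. Let $\widetilde{\mathcal U}_s=\e^{-is(K_R+W_Q)/\hbar}$. Two applications of Duhamel's formula give
\[
\norm{(\mathcal U_t-\widetilde{\mathcal U}_t)\rho_0^{1/2}}_2\leq\frac t\hbar\Bigl(\norm{W-W_Q}+\sup_{s\leq t}\norm{(K-K_R)\xi_s}_2\Bigr).
\]
This is negligible by Lemma~\ref{lem:fast}, because $t/\hbar\leq N^{A+1}$.

Let $n=\lceil(1+t)v_*N^\delta\rceil$ and $\tau=t/n$, so that $v_*\tau\leq N^{-\delta}$. Fix $r\geq(A+4)/\delta$ and let $\mathcal T=\Sigma_\tau^n$, with $\Sigma_\tau$ from Lemma~\ref{lem:consistency}. Then
\begin{equation}\label{eq:telescope}
\widetilde{\mathcal U}_t-\mathcal T=\sum_{k=0}^{n-1}\widetilde{\mathcal U}_{t-(k+1)\tau}\,\bigl(\widetilde{\mathcal U}_\tau-\Sigma_\tau\bigr)\,\Sigma_\tau^k .
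\end{equation}
Each local error is transported by the interacting flow, which preserves its norm. Hence
\[
\norm{\widetilde{\mathcal U}_t-\mathcal T}\leq C\,\frac{Nt}\hbar\,N^{-r\delta}\leq CN^{-2}.
\]
Finally, $\mathcal T\in\mathcal P(CnQ^d\log N)$, and $nQ^d\log N\leq C\mathcal M_\eta(t)$ by the choice of $\delta$.
\end{proof}

Membership of $\mathcal P(M)$ is used as follows. Let $\sigma\geq0$ be trace class, and let $X$ be bounded and self-adjoint. Since $\tr(\sigma\mathcal T^*\e^X\mathcal T)=\norm{\e^{X/2}\mathcal T\sigma^{1/2}}_2^2$, the triangle inequality and~\eqref{eq:entropy} give
\begin{equation}\label{eq:transfer}
\av{\mathcal T^*X\mathcal T}_0\leq S(\rho_0\,|\,\sigma)+2M+\sup_u\,\log\tr\bigl(\sigma\,(u^*)^{\otimes N}\e^Xu^{\otimes N}\bigr),
\end{equation}
where the supremum runs over the unitary operators on $\mathfrak h$.

\subsection{Proof of Proposition~\ref{prop:casimir}}

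\begin{proof}
The left-hand side is at most $1$, so we may assume that $\theta^2:=(\Ent(\rho_0)+\mathcal M_\eta(t))/N\leq1$. In particular $t\leq N$. Let $\Pi$ be the projection onto the first $r$ eigenvectors of $\gamma_t$, and let $\Lambda=\sum_{i\leq r}\lambda_i(\gamma)\leq N$. We apply~\eqref{eq:transfer} with $\sigma=\omega^N$ and $X=\theta\,\dG(\Pi)$. By~\eqref{eq:laplace} and Ky Fan's inequality $\tr(\gamma u^*\Pi u)\leq\Lambda$, the supremum is at most $(\e^\theta-1)\Lambda\leq\theta\Lambda+\theta^2N$. Together with~\eqref{eq:approx}, this gives
\[
\tr(\Pi\gamma_t)\leq\Lambda+\theta N+\frac{\Ent(\rho_0)+2M}\theta+\frac CN\leq\Lambda+C\theta N.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Propagation of chaos up to the collisional time scale}\label{sec:proofmain}

Write $h=h_\gamma$. The relative entropy changes only through the expectation of $\dG(\varphi(h))$. We split
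\[
\varphi(s)=\beta s-\psi(s),\qquad0\leq\psi'\leq\beta .
\]
The linear part is controlled by the conservation of energy. It remains to show that the expectation of $\dG(\psi(h))$ cannot decrease much. For a non-interacting evolution started from $\omega$, this is Gardner's observation: the largest occupation numbers already sit on the lowest levels of $\psi(h)$. We need it in exponential form.

The operator $h$ has compact resolvent, $\e^{-sh}$ is trace class for $s>0$, and $h\geq h_*:=-\norm U_{L^\infty}-\norm V_{L^\infty}$. Let
\begin{equation}\label{eq:psiN}
\theta=\alpha/\beta,\qquad\psi_N(s)=\psi(\min\{s,N\})-\psi(h_*),\qquad\Psi=\dG(\psi_N(h)).
\end{equation}
Then $0\leq\Psi\leq CN^2$, and both $\psi_N$ and $\varphi-\theta\psi_N$ are non-decreasing.

\begin{lemma}[Exponential rearrangement inequality]\label{lem:gardner}
For every unitary operator $u$ on $\mathfrak h$,
\[
\tr\bigl(\omega^N\e^{\theta\Psi}\,(u^*)^{\otimes N}\e^{-\theta\Psi}u^{\otimes N}\bigr)\leq1 .
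\]
\end{lemma}

\begin{proof}
Let $a=\e^{-\varphi(h)+\theta\psi_N(h)}$, $b=\e^{-\theta\psi_N(h)}$ and $T=a^{1/2}u^*bu\,a^{1/2}$. The operator $T$ is positive and trace class. Since $\det(1+T)=\sum_n\tr\bigwedge^nT$, the quantity to be bounded is
\[
\frac{\tr\bigwedge^NT}{\det(1+\e^{-\varphi(h)})}\leq\frac{\det(1+T)}{\det(1+ab)} .
\]
Order an eigenbasis of $h$ by increasing eigenvalue. The corresponding eigenvalues $a_i$ and $b_i$ of $a$ and $b$ are both non-increasing. Hence, for every $n$,
\[
\prod_{i\leq n}\lambda_i(T)=\norm{\textstyle\bigwedge^nT}\leq\norm{\textstyle\bigwedge^na}\,\norm{\textstyle\bigwedge^nb}=\displaystyle\prod_{i\leq n}a_ib_i .
\]
Thus $(\log\lambda_i(T))$ is weakly majorized by $(\log a_ib_i)$. Weak majorization implies the corresponding inequality for sums of any convex increasing function~\cite[Chapter~1]{Simon}. The function $y\mapsto\log(1+\e^y)$ gives $\det(1+T)\leq\det(1+ab)$.
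\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The energy is finite and conserved. Therefore the von Neumann entropy, which is also conserved, and $\Ent(\rho_t)$ are finite. Since $\log\omega^N=-\dG(\varphi(h))+\log\det(1-\gamma)$, we have
\begin{equation}\label{eq:split}
\Ent(\rho_t)=\Ent(\rho_0)+\beta I_1+I_2,\qquad I_1=\av{\dG(h)}_t-\av{\dG(h)}_0,\qquad I_2=\av{\dG(\psi(h))}_0-\av{\dG(\psi(h))}_t .
\end{equation}

\paragraph{Step 1. Bound of $I_1$.}
Write $X[a]=\dG(a)-\tr\gamma a$. Expanding the interaction around $\varrho_\gamma$ gives $H=\dG(h)+\mathcal W+\mathrm{const}$, where
\[
\mathcal W=\frac1{2N}\sum_q\widehat V(q)\Bigl(X[\cos(q\cdot x)]^2+X[\sin(q\cdot x)]^2\Bigr).
\]
Let $V_\pm=\sum_q\max\{\pm\widehat V(q),0\}$. By the conservation of energy and~\eqref{eq:variance},
\begin{equation}\label{eq:I1}
I_1=\av{\mathcal W}_0-\av{\mathcal W}_t\leq8V_+\bigl(\Ent(\rho_0)+\log3\bigr)+8V_-\bigl(\Ent(\rho_t)+\log3\bigr).
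\end{equation}

\paragraph{Step 2. Bound of $I_2$.}
Since $0\leq\eps(p)\leq|p|^2/2$, condition~\eqref{eq:standing} gives $\av{h_1^2}_0\leq C$. If $t>N$, it is enough to note that
\[
I_2\leq\beta N\av{h_1-h_*}_0\leq CN\leq C\mathcal M_\eta(t).
\]
Let now $t\leq N$. From $0\leq\psi(s)-\psi(\min\{s,N\})\leq\beta s^2/N$ we obtain
\begin{equation}\label{eq:cut}
I_2\leq\av\Psi_0-\av\Psi_t+C .
\end{equation}
We apply~\eqref{eq:transfer} with $X=-\theta\Psi$ and $\sigma=\omega^N\e^{\theta\Psi}$. The two factors of $\sigma$ commute, so $S(\rho_0\,|\,\sigma)=\Ent(\rho_0)-\theta\av\Psi_0$. By Lemma~\ref{lem:gardner}, the supremum in~\eqref{eq:transfer} is at most $0$. Therefore
\[
\theta\bigl(\av\Psi_0-\av{\mathcal T^*\Psi\mathcal T}_0\bigr)\leq\Ent(\rho_0)+2M .
\]
By~\eqref{eq:approx}, replacing $\av{\mathcal T^*\Psi\mathcal T}_0$ by $\av\Psi_t$ costs at most a constant. Hence, for all $t\geq0$,
\begin{equation}\label{eq:I2}
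I_2\leq\theta^{-1}\Ent(\rho_0)+C\mathcal M_\eta(t).
\end{equation}

\paragraph{Step 3. Conclusion.}
Substituting~\eqref{eq:I1} and~\eqref{eq:I2} into~\eqref{eq:split}, we find
\[
(1-8\beta V_-)\,\Ent(\rho_t)\leq\bigl(1+8\beta V_++\beta/\alpha\bigr)\Ent(\rho_0)+C\mathcal M_\eta(t).
\]
The factor on the left is positive by~\eqref{eq:stable}, which proves the first bound in~\eqref{eq:main}. The second follows from the Cauchy--Schwarz inequality and~\eqref{eq:variance} with $a=\operatorname{sgn}(\gamma_t-\gamma)$. For the last assertions, apply~\eqref{eq:main} with $\eta/2$ in place of $\eta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:classical}: Classical particles}\label{sec:classical}

Here the expansion of Proposition~\ref{prop:approx} is replaced by a finite list of force fields, one of which is close to the true field. Bounding a sum over this list is a description-length argument, of the kind used in adaptive data analysis~\cite{Dwork}.

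\begin{proof}
Assume that $S_0:=S(F_0\,|\,f^{\otimes N})$ is finite. Identity~\eqref{eq:split} holds by Liouville's theorem. Inequality~\eqref{eq:variance} holds for functions $a$ with $|a|\leq1$, because the tail bound used in its proof follows from Hoeffding's inequality. Thus Steps~1 and~3 of Section~\ref{sec:proofmain}, the case $t>N$ and~\eqref{eq:cut} carry over. Let $\Phi_t$ be the flow of~\eqref{eq:newton}, and let $\Psi=\sum_j\psi_N(h(x_j,p_j))$. It remains to prove, for $t\leq N$, that
\begin{equation}\label{eq:clgoal}
\int(\Psi-\Psi\circ\Phi_t)\dd F_0\leq\theta^{-1}S_0+CN^\eta(1+t)^{\kappa+7/2}.
\end{equation}
Let $\Omega$ be the set of initial data with $\max_j|P_j|\leq N^{\eta/2}$. The probability $F_0(\Omega^c)$ is negligible and $0\leq\Psi\leq CN^2$, so $\Omega^c$ contributes at most $C$ to~\eqref{eq:clgoal}.

\paragraph{Step 1. Analyticity of the force.}
Take initial data in $\Omega$. The conservation of energy gives $N^{-1}\sum_k|P_k|\leq CN^{\eta/2}$ at all times. Moreover,
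\[
\frac{\mathrm d}{\mathrm ds}\Bigl(\frac{|P_j|^2}2+U(X_j)+\frac1N\sum_kV(X_j-X_k)\Bigr)=-\frac1N\sum_k\nabla V(X_j-X_k)\cdot P_k .
\]
Hence $|P_j(s)|\leq v:=CN^{\eta/2}\sqrt{1+t}$ for all $j$ and $s\leq t$.

Choose $a>0$ such that $U$ and $V$ extend to bounded holomorphic functions on $\{|\operatorname{Im}x|<4a\}$. On $\{\max_j|\operatorname{Im}X_j|\leq a\}$, the forces are bounded and Lipschitz for the maximum norm, uniformly in $N$. By Picard iteration, there is a constant $b>0$ such that, for each $s_0\in[0,t]$, the solution extends holomorphically to $|s-s_0|\leq b/v$ with $|\operatorname{Im}X_j|\leq a$. On this disc, the Fourier coefficients of the field
\[
E(s,x)=-\frac1N\sum_k\nabla V(x-X_k(s))=\sum_qE_q(s)\e^{iq\cdot x}
\]
are holomorphic and satisfy $|E_q|\leq C\e^{-a|q|}$. They vanish whenever $\widehat V(q)=0$.

\paragraph{Step 2. A finite list of fields.}
Let $L\geq1$ be an integer. Cut $[0,t]$ into at most $C(1+t)v$ intervals of length at most $b/(2v)$. On the interval starting at $s_0$, discard the modes $|q|>L$. Replace each remaining $E_q$ by its Taylor polynomial of degree $L$ in the variable $(s-s_0)v/b\in[0,\frac12]$. By Cauchy's estimates, the coefficients are bounded by $C\e^{-a|q|}$. Round their real and imaginary parts to the nearest multiple of $\e^{-L}$, and take the real part of the resulting field.

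This produces a field $\widetilde E$ with $\norm{E-\widetilde E}_{L^\infty}\leq C\e^{-a'L}$, for some constant $a'>0$. Each interval requires at most $CL^{\kappa+1}$ coefficients, and each coefficient takes at most $\e^{CL}$ values. So $\widetilde E$ belongs to a deterministic list $\mathcal L$ with
\[
\log|\mathcal L|\leq C(1+t)\,v\,L^{\kappa+2}.
\]
Let $\phi^{\widetilde E}$ be the time-$t$ map of one particle subject to the force $-\nabla U+\widetilde E$. It preserves Lebesgue measure. The true force is Lipschitz in $x$ with constant $C$. By Gr\"onwall's inequality, the choice $L=\lceil C(t+\log N)\rceil$ with $C$ large therefore ensures that every particle lies, at time $t$, within $N^{-2}$ of the image of its initial state under $\phi^{\widetilde E}$. With this choice, $\log|\mathcal L|\leq CN^\eta(1+t)^{\kappa+7/2}$.

\paragraph{Step 3. Rearrangement.}
The function $\psi_N\circ h$ is Lipschitz with constant $C\sqrt N$. Consequently,
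\[
\int_\Omega\e^{\theta(\Psi-\Psi\circ\Phi_t)}\dd f^{\otimes N}\leq C\sum_{\widetilde E\in\mathcal L}\Bigl(\int g_1\,(g_2\circ\phi^{\widetilde E})\dd x\dd p\Bigr)^N,\qquad g_1=\e^{-\varphi(h)+\theta\psi_N(h)},\quad g_2=\e^{-\theta\psi_N(h)} .
\]
Both $g_1$ and $g_2$ are non-increasing functions of $h$, so their superlevel sets are nested. The layer-cake formula then gives $\int g_1\,(g_2\circ\phi^{\widetilde E})\leq\int g_1g_2=1$, and the right-hand side is at most $C|\mathcal L|$. The classical form of~\eqref{eq:entropy}, with $X=\theta(\Psi-\Psi\circ\Phi_t)\mathbf 1_\Omega$, yields $\int X\dd F_0\leq S_0+\log(1+C|\mathcal L|)$. This proves~\eqref{eq:clgoal}.
\end{proof}

\section{Proofs of the auxiliary results}\label{sec:auxproofs}

Operator estimates in this section are carried out on $\mathfrak h^{\otimes N}$. They rest on the identity
\begin{equation}\label{eq:shift}
a(p)\,\e^{iq\cdot x}=\e^{iq\cdot x}\,a(p+\hbar q).
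\end{equation}

\subsection{Proof of the consistency estimate, Lemma~\ref{lem:consistency}}

\begin{proof}
Let $X=-iK_R/\hbar$ and $Y=-iW_Q/\hbar$, which are bounded and skew-adjoint. Suzuki~\cite{Suzuki} constructed, for every $r$, a product
\[
\Sigma_\tau=\e^{\tau Z_1}\cdots\e^{\tau Z_m}
\]
whose Taylor series in $\tau$ agrees with that of $\e^{\tau(X+Y)}$ up to and including degree $r$. Each $Z_l$ is a real multiple of $X$ or of $Y$. These multiples and $m$ depend only on $r$. In particular $\Sigma_\tau$ is unitary.

\paragraph{Step 1. Expansion of the factors.}
A factor generated by $X$ is of the form $u^{\otimes N}$. For the other factors, write
\[
W_Q=\sum_jU_Q(x_j)+\frac N2\sum_{|q|\leq Q}\widehat V(q)\bigl(y_q^2+\tilde y_q^2\bigr),\qquad y_q=\frac1N\sum_j\cos(q\cdot x_j),\quad\tilde y_q=\frac1N\sum_j\sin(q\cdot x_j).
\]
All these terms commute. A factor generated by $Y$ is thus the product of one operator $u^{\otimes N}$ and of at most $CQ^d$ operators $\e^{i\lambda y^2}$, where $y$ is some $y_q$ or $\tilde y_q$ and $|\lambda|\leq C_rN/\hbar$. Multiply the function $y\mapsto\e^{i\lambda y^2}$ by a fixed smooth cutoff that equals $1$ on $[-1,1]$ and is supported in $(-\pi,\pi)$. The result has $H^1$ norm at most $C(1+|\lambda|)$, so its Fourier series gives
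\[
\e^{i\lambda y^2}=\sum_{n\in\Z}z_n\e^{iny}\quad\text{for }|y|\leq1,\qquad\sum_n|z_n|\leq C(1+|\lambda|)\leq C_rN^{A+1}.
\]
Each of $\e^{iny_q}$ and $\e^{in\tilde y_q}$ is of the form $u^{\otimes N}$. Hence $\Sigma_\tau\in\mathcal P(C_rQ^d\log N)$.

\paragraph{Step 2. Reduction to commutators.}
We recall the argument of~\cite{CSTWZ}. Let $\mathfrak c_r$ be the largest norm of a nested commutator $[B_r,[\dots,[B_1,B_0]]]$ with all $B_i\in\{X,Y\}$. We have $\partial_\tau\Sigma_\tau=G(\tau)\Sigma_\tau$, where
\[
G(\tau)=\sum_{l=1}^m\Ad(\e^{\tau Z_1})\cdots\Ad(\e^{\tau Z_{l-1}})Z_l .
\]
For skew-adjoint $Z$, Taylor's formula shows that $\Ad(\e^{\tau Z})B$ differs from $\sum_{k<n}\tau^k\ad_Z^kB/k!$ by at most $\tau^n\norm{\ad_Z^nB}$. Expand the conjugations from the innermost outwards, choosing $n$ each time so that the remainder has total degree $r$ in $\tau$. The remaining conjugations do not change the norm of a remainder. So $G(\tau)$ is within $C_r\mathfrak c_r\tau^r$ of a polynomial of degree less than $r$. The order condition implies $G(\tau)=X+Y+O(\tau^r)$ as $\tau\to0$, so this polynomial is the constant $X+Y$. By Duhamel's formula,
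\[
\norm{\e^{\tau(X+Y)}-\Sigma_\tau}\leq C_r\,\mathfrak c_r\,\tau^{r+1}.
\]

\paragraph{Step 3. Bound of the commutators.}
For $J\subset\{1,\dots,N\}$, consider operators acting on the particles in $J$ and given by symbols $(a_q)$:
\[
O=\sum_{q\in(\Z^d)^J}\e^{iq\cdot x}a_q(p),\qquad|O|_n=\sum_q(1+|q|)^n\sum_{|\mu|\leq n}\norm{\partial^\mu a_q}_{L^\infty},
\]
where $x=(x_j)_{j\in J}$ and $p=(p_j)_{j\in J}$. Then $\norm O\leq|O|_0$. By~\eqref{eq:shift}, the commutator $[K_R,O]$ acts on $J$ and has symbols $a_q(p)\sum_{j\in J}(\eps_R(p_j+\hbar q_j)-\eps_R(p_j))$. From~\eqref{eq:speed},
\[
|[K_R,O]|_n\leq C_{n,|J|}\,\hbar v_*\,|O|_{n+1}.
\]
The operator $W_Q$ is a weighted sum of terms $w=U_Q(x_j)$, of weight $1$, and $w=V_Q(x_j-x_k)$, of weight $1/(2N)$. Each satisfies $|w|_n\leq C_n$. The total weight is at most $2N$, and the weight of the terms involving a particle of $J$ is at most $2|J|$. The other terms commute with $O$. For $w=\sum_{q'}\widehat w(q')\e^{iq'\cdot x}$,
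\[
[O,w]=\sum_{q,q'}\e^{i(q+q')\cdot x}\,\widehat w(q')\bigl(a_q(p+\hbar q')-a_q(p)\bigr).
\]
If $w$ involves a particle of $J$, this operator acts on at most $|J|+1$ particles, and $|[O,w]|_n\leq C_{n,|J|}\hbar|O|_{n+1}$.

In a nonzero nested commutator we may assume that $B_0=Y$. We expand this entry into its terms and apply the two estimates above $r$ times in total. Since $v_*\geq1$, this gives $\mathfrak c_r\leq C_r\hbar^{-r-1}N(\hbar v_*)^r=C_rNv_*^r/\hbar$, as required.
\end{proof}

\subsection{Proof of the bound on fast particles, Lemma~\ref{lem:fast}}

\begin{proof}
In this proof, $H_Q=K+W_Q$ and $\av X_s=\tr(\xi_s^*X\xi_s)$. The operator $W_Q$ shifts momenta by bounded amounts, so it is bounded on every space with a polynomial weight in the momenta. By the Dyson series, $\xi_s$ is a smooth function of $s$ with values in each of these spaces, which justifies the computations below. We write $H_Q=\eps(p_1)+w+H'$, where $H'$ acts on particles $2,\dots,N$ and
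\[
w=\sum_{|q|\leq Q}\e^{iq\cdot x_1}w_q,\qquad w_q=\widehat U(q)+\frac{\widehat V(q)}N\sum_{k\neq1}\e^{-iq\cdot x_k}.
\]
Note that $\norm{w_q}\leq C_n(1+|q|)^{-n}$ for every $n$.

\paragraph{Step 1. Linear growth of momenta.}
Let $\ell=(1+|p_1|^2)^{1/2}$. By~\eqref{eq:shift} and the mean value theorem, $\norm{[\ell^n,w]\,\ell^{1-n}}\leq C_n\hbar$. Duhamel's formula gives
\[
\norm{\ell^n\xi_s}_2\leq\norm{\ell^n\xi_0}_2+C_n\int_0^s\norm{\ell^{n-1}\xi_{s'}}_2\dd s' .
\]
By induction and~\eqref{eq:standing}, $\norm{\ell^n\xi_s}_2\leq C_n(1+s)^n$. By symmetry and the Cauchy--Schwarz inequality, for $s\leq t\leq N$,
\[
\norm{(K-K_R)\xi_s}_2\leq N\av{|p_1|^8}_s^{1/4}\av{\mathbf 1_{|p_1|\geq R}}_s^{1/4}\leq CN^3\av{\mathbf 1_{|p_1|\geq R}}_s^{1/4}.
\]
It therefore suffices to show that $\sup_{s\leq t}\av{\mathbf 1_{|p_1|\geq R}}_s$ is negligible. If $c<\infty$, then $R=N^2$ and this follows from Markov's inequality. From now on $c=\infty$.

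\paragraph{Step 2. Moments of the mean kinetic energy.}
Let $D=1+N^{-1}\sum_k|p_k|^2=1+2(H_Q-W_Q)/N$. By~\eqref{eq:shift}, $\norm{D^nW_QD^{-n}}\leq C_nN$. Hence
\[
\norm{D^n\xi}_2\leq C_n\norm{D^{n-1}\xi}_2+2\norm{D^{n-1}(H_Q/N)\xi}_2,\qquad\norm{D^{n-1}(H_Q/N)\xi}_2\leq C_n\norm{D^n\xi}_2 .
\]
By induction, $\norm{D^n\xi}_2$ is equivalent to $\sum_{l\leq n}\norm{(H_Q/N)^l\xi}_2$, uniformly in $N$. The latter quantity is conserved. Using~\eqref{eq:standing} and Jensen's inequality at $s=0$, we deduce that $\av{D^n}_s\leq C_n$ for all $s$ and $n$.

\paragraph{Step 3. Crossing a momentum shell.}
Let $R_0=N^{2\delta}\sqrt{1+t}=N^{-\delta}R$. We may assume that $N$ is so large that $2Q\leq R_0$. For integers $l\geq1$, define
\[
\Pi_l=\mathbf 1_{|p_1|\geq lR_0},\qquad\pi_l=\sup_{s\leq t}\av{\Pi_l}_s .
\]
We claim that
\begin{equation}\label{eq:shell}
\pi_{l+2}\leq C_lN^{-3\delta}\pi_l+\text{negligible}.
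\end{equation}
Iterating from $\pi_1\leq1$ gives $\pi_{2n+1}\leq C_nN^{-3n\delta}$. Since $R\geq(2n+1)R_0$ for large $N$, the claim completes the proof.

Let $\chi$ be smooth and non-decreasing, with $\chi=0$ below $(l+1)^2/2$ and $\chi=1$ above $(l+2)^2/2$. Set $g(p)=\chi(\eps(p)/R_0^2)$, so that $\Pi_{l+2}\leq g(p_1)\leq\Pi_{l+1}$. For $|q|\leq Q$, let
\[
b_q(p)=\frac1{R_0^2}\int_0^1\chi'\Bigl(\frac{(1-y)\eps(p)+y\,\eps(p+\hbar q)}{R_0^2}\Bigr)\dd y .
\]
Then $g(p+\hbar q)-g(p)=b_q(p)\bigl(\eps(p+\hbar q)-\eps(p)\bigr)$ and $|b_q|+|\nabla b_q|\leq C_lR_0^{-2}$. Moreover, $b_q(p)\neq0$ implies $\max\{|p|,|p+\hbar q|\}\geq(l+1)R_0$. Introduce the corrector
\[
B=\sum_{|q|\leq Q}\e^{iq\cdot x_1}b_q(p_1)\,w_q .
\]
By~\eqref{eq:shift}, $[\eps(p_1),B]=[g(p_1),w]$. Therefore $[H_Q,g(p_1)+B]=[w,B]+[H',B]$, and
\begin{align*}
[w,B]&=\sum_{q,q'}\e^{i(q+q')\cdot x_1}\bigl(b_q(p_1)-b_q(p_1+\hbar q')\bigr)w_qw_{q'},\\
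[H',B]&=\sum_q\e^{iq\cdot x_1}b_q(p_1)\,\frac{\widehat V(q)}N\sum_{k\neq1}\e^{-iq\cdot x_k}\Bigl(\frac{\hbar^2|q|^2}2-\hbar\,q\cdot p_k\Bigr).
\end{align*}
Because $2Q\leq R_0$, these two operators and $B$ are unchanged when multiplied by $\Pi_l$ on either side. Also $N^{-1}\sum_k\norm{|p_k|\xi}_2\leq\norm{D^{1/2}\xi}_2$, and $D\geq1$ commutes with $\Pi_l$. It follows that
\[
|\av B_s|\leq C_lR_0^{-2}\pi_l,\qquad\Bigl|\frac{\mathrm d}{\mathrm ds}\av{g(p_1)+B}_s\Bigr|\leq C_lR_0^{-2}\av{\Pi_lD}_s\leq C_lR_0^{-2}\Bigl(N^\delta\pi_l+\av{D\,\mathbf 1_{D>N^\delta}}_s\Bigr).
\]
The last expectation is negligible by Step~2, and $\av{g(p_1)}_0$ is negligible by~\eqref{eq:standing}. Integrating in time and using $(1+t)R_0^{-2}N^\delta=N^{-3\delta}$, we obtain~\eqref{eq:shell}.
\end{proof}

\subsection{Proof of the concentration estimate, Lemma~\ref{lem:concentration}}

\begin{proof}
Summing over the particle number gives
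\[
\tr\bigl(\omega\,\e^{\dG(a)}\bigr)=\det(1-\gamma)\det\Bigl(1+\frac\gamma{1-\gamma}\,\e^a\Bigr)=\det\bigl(1+\gamma^{1/2}(\e^a-1)\gamma^{1/2}\bigr).
\]
The operator in the last determinant is positive, so~\eqref{eq:laplace} follows from $1+y\leq\e^y$.

Let now $\norm a\leq1$ and $X=\dG(a)-\tr\gamma a$. Since $\e^y\leq1+y+y^2$ for $|y|\leq1$, we have $\tr(\omega\,\e^{\lambda X})\leq\e^{\lambda^2N}$ for $|\lambda|\leq1$. Markov's inequality with $\lambda=\pm s/(2N)$ gives
\[
\tr\bigl(\omega^N\mathbf 1_{|X|>s}\bigr)\leq2\e^{-s^2/(4N)}
\]
for $0\leq s\leq2N$. This remains true for $s>2N$, because $\norm X\leq2N$ on $\bigwedge^N\mathfrak h$. Consequently,
\[
\tr\bigl(\omega^N\e^{X^2/(8N)}\bigr)\leq1+\int_0^\infty\e^y\cdot2\e^{-2y}\dd y=3,
\]
and~\eqref{eq:variance} follows from~\eqref{eq:entropy}.
\end{proof}

\end{document}
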